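\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\K}{\mathbb K}
\newcommand{\Ko}{\K^\circ}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Rs}{\mathcal R}
\newcommand{\Ds}{D_\Sigma}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\inte}{int}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{proviso}{Proviso}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\title{Restrained structures and i-minimal open cores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A definably complete expansion of an ordered group has i-minimal open core
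exactly when no definable discrete subset of the plane has a somewhere dense
projection. In particular, either an expansion of the real field by closed sets
defines $\Z$, or every set it defines has interior or is nowhere dense. We also
obtain a dimension theory for these open cores, and characterise the structures
with d-minimal open core.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $\K$ be a definably complete expansion of an ordered group, and let $\Ko$ be
its open core, the reduct generated by the definable open sets. When $\K$
expands a field, Fornasiero proved that $\Ko$ is locally o-minimal iff every
definable discrete subset of $\K$ is closed and bounded
\cite[Thm.~3.3]{For10}, \cite{For13}. This extended the results on o-minimal
open cores in \cite{MS99,DMS10}; a version for groups is due to Fujita
\cite{Fuj21}. One would like similar criteria for two weaker kinds of tameness.
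\begin{enumerate}
\item The first is d-minimality. A sufficient condition for $\Ko$ to be
d-minimal was conjectured in \cite[Conj.~13.1]{For10}.
\item The second is i-minimality, also called noiselessness: every definable
unary set has interior or is nowhere dense. If an expansion of the real field
defines $\Z$, its open core is not i-minimal. The assertion that this is the only
obstruction arose in Miller's programme \cite{Mil05}, and is known as the main
conjecture on expansions of the real field \cite{And26}. More generally, it is
conjectured that every expansion of $(\R,<,+)$ without a somewhere dense
$\omega$-orderable set has i-minimal open core \cite[Conj.~1]{Wal22}.
\end{enumerate}
We prove these conjectures, for all definably complete expansions of ordered
groups. The results are stated in \S\ref{sec:main}.

Three kinds of partial results on the second problem were known. The conclusion
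holds for projections of closed sets \cite{For11,FHW17,HM20}; complements of such
projections are the obstacle to going further. It holds for expansions of
o-minimal structures on $(\R,<,+)$ by zero-dimensional closed sets, by work of
Friedman and Miller \cite{FM01} (see \cite[Thm.~2.10]{Wal22}). And it holds for
NIP expansions of $(\R,<,+)$, by Walsberg \cite{Wal22}, and for all NTP$_2$
structures $\K$, by And\'ujar Guerrero \cite{And26}.

The proofs in \cite{For10} and \cite{And26} show that projections of constructible sets are
constructible. Nothing of the sort is true in general: an expansion of the real
field by a closed set can define sets at every projective level without defining
$\Z$ \cite{FKMS10}. We therefore do not try to bound the complexity of definable
sets. A constructible set is a union of atoms of a finite family of closed sets.
We consider instead \emph{arbitrary} unions of atoms of a \emph{definably
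countable} family of closed sets. Complements then cause no difficulty, and a
compactness argument handles projections (\S\ref{sec:pc}). The boundary of such
a union is controlled by the boundaries of the members of the family.

The new ingredients are Lemma~\ref{lem:power} and \S\ref{sec:pc}; admitting
arbitrary unions is in the spirit of \cite{FM01}. The results of
\S\ref{sec:baire} and \S\ref{sec:fibres} adapt arguments from
\cite{MS99,For10,For11,FHW17}, and Lemma~\ref{lem:cantor} has precursors in
\cite[\S7.4]{For10} and \cite{HW18}. We prove them all, since we need them for
definably complete groups. The constructibility argument in \S\ref{sec:dmin}
follows Miller \cite{Mil05}.

\section{Conventions, basic definitions, and notation}

\begin{proviso}
Throughout, $\K$ expands a non-trivial divisible ordered abelian group and is
\textbf{definably complete}: every non-empty bounded definable subset of $\K$ has
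a supremum.
\end{proviso}

Unless another structure is named, definability refers to $\K$, and parameters
are allowed. The \textbf{open core} $\Ko$ is the structure on $\K$ generated by
the definable open subsets of all the $\K^n$.

We write $\abs x$ for the maximum norm. A \textbf{box} is a product of bounded
open intervals, and $\K^0$ is a point. Closure and interior are $\cl X$ and
$\inte X$; we put $\partial X:=\cl X\setminus X$ and
$\bd X:=\cl X\setminus\inte X$. For $X\subseteq\K^n\times\K^m$, the projection on
$\K^n$ is $\pi X$, and the fibre over $u\in\K^n$ is $X_u$.

\begin{definition}
A definable set is \textbf{d-compact} if it is closed and bounded, and
\textbf{constructible} if it is a Boolean combination of definable open sets.
A \textbf{pseudo-finite set} is a discrete d-compact subset of $\K$.
A \textbf{Cantor set} is a non-empty closed nowhere dense definable subset of
$\K$ without isolated points.

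A \textbf{chain} is a definable family of sets that is totally ordered by
inclusion. A \textbf{pseudo-countable set} is the union of a chain of
pseudo-finite sets. A definable family $(X_{r,s})_{r,s>0}$ is \textbf{monotone}
if it increases with $r$ and decreases with $s$. A \textbf{$\Ds$ set} is the
union of a monotone family of d-compact sets.
\end{definition}

\begin{definition}
$\K$ is \textbf{i-minimal} if every definable subset of $\K$ has interior or is
nowhere dense, and \textbf{locally o-minimal} if every definable subset of $\K$
has discrete boundary. It is \textbf{d-minimal} if, in every $\K'\equiv\K$, every
definable unary set is the union of an open set and finitely many discrete sets.
\end{definition}

\begin{definition}
For $X\subseteq\K^n$, $\dim X$ is the largest $d$ such that some coordinate
projection of $X$ to $\K^d$ is somewhere dense; $\dim\emptyset:=-\infty$.
\end{definition}

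Clearly $\dim\cl X=\dim X$ and $\dim(X\cup Y)=\max(\dim X,\dim Y)$.

Boxes are definably connected, and continuous definable images of d-compact sets
are d-compact \cite{Mil01}. Hence the $\Ds$ sets are closed under finite unions,
finite intersections and coordinate projections; they include the constructible
sets. We also need the following form of \cite[Lemma~1.9]{Mil01}.

\begin{lemma}\label{lem:compact}
A downward directed definable family of non-empty d-compact subsets of $\K^n$ has
non-empty intersection.
\end{lemma}
\begin{proof}
If $n=1$, the supremum of the minima lies in every member. If $n>1$, choose a
point common to the projections on the first coordinate, and apply induction to
the fibres over it.
\end{proof}

\section{Structures with i-minimal open core}\label{sec:main}

\begin{thm}\label{thm:main}
The following are equivalent:
\begin{enumerate}
\item for every definable discrete $S\subseteq\K^2$, the set $\pi S\subseteq\K$
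is nowhere dense;
\item every pseudo-countable set is nowhere dense;
\item for every $n$, the union of any chain of nowhere dense subsets of $\K^n$ is
nowhere dense;
\item the \textbf{open core} of $\K$ is \textbf{i-minimal};
\item for every $n$, every subset of $\K^n$ definable in $\Ko$ has nowhere dense
boundary.
\end{enumerate}
Moreover, under these conditions the following hold for every $A$ definable
in~$\Ko$.
\begin{enumerate}
\item[I.] If $A\subseteq\K^n\times\K^m$ and $\pi A$ is somewhere dense, then $A$
contains the graph of a continuous definable map $V\to\K^m$, for some box
$V\subseteq\K^n$.
\item[II.] If $A\subseteq\K^n\times\K$ and all non-empty fibres $A_u$ have
dimension $e$, then $\dim A=\dim\pi A+e$.
\end{enumerate}
\end{thm}

The proof is in \S\ref{sec:proof}. By (5), on sets definable in $\Ko$ our $\dim$
agrees with the usual one, defined by projections with interior. By II, it is a
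dimension function on $\Ko$ in the sense of \cite[\S1]{vdD89}. In particular, it
does not increase under maps definable in $\Ko$, continuous or not.

\begin{definition}
$\K$ is \textbf{restrained} if it satisfies the conditions of
Theorem~\ref{thm:main}.
\end{definition}

For fields, this agrees with the terminology of \cite{FH15}:

\begin{corollary}\label{cor:field}
Let $\K$ expand an ordered field. Then $\Ko$ is i-minimal iff $\K$ defines no
discrete subring containing $1$. In particular, an expansion of the real field
has i-minimal open core iff it does not define $\Z$.
\end{corollary}
\begin{proof}
By \cite[Thm.~A]{FH15} (by \cite{Hie10} over $\R$), if $\K$ defines no such
subring, then $f(S)$ is nowhere dense for every definable discrete
$S\subseteq\K^n$ and every definable $f:\K^n\to\K$. This gives (1). If $Z$ is
such a subring, then $\{(a/b,b):a,b\in Z,\ b>0\}$ is discrete and has dense first
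projection.
\end{proof}

An expansion of $(\R,<,+)$ is of \textbf{type A} if no somewhere dense subset of
$\R$ has a definable order of type $\omega$. Over $\R$ the pseudo-finite sets are
finite, so by Lemma~\ref{lem:order} type A is condition (2).

\begin{corollary}\label{cor:typeA}
An expansion of $(\R,<,+)$ has i-minimal open core iff it is of type~A.
\end{corollary}

This proves Conjecture~1 of \cite{Wal22}, and with it Conjecture~2, which is shown
there to be a special case. Stronger forms of tameness of $\Ko$ can now be read
off the closed definable sets.

\begin{thm}\label{thm:closed}
\leavevmode
\begin{enumerate}
\item $\Ko$ is locally o-minimal iff every closed nowhere dense definable subset
of $\K$ is discrete.
\item Every non-empty subset of $\K$ definable in $\Ko$ has interior or an
isolated point iff $\K$ defines no Cantor set.
\item $\Ko$ is \textbf{d-minimal} iff for every closed definable
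$C\subseteq\K^m\times\K$ there is $k\in\N$ such that every nowhere dense fibre
$C_u$ is a union of $k$ discrete sets. In this case every set definable in $\Ko$
is constructible.
\end{enumerate}
\end{thm}

Part (1) is the criterion of \cite{For10,Fuj21}, included for comparison. The
proof is in \S\ref{sec:dmin}.

\begin{example}
Addition cannot be omitted in Corollary~\ref{cor:typeA}. Following an example in
\cite{Wal22}, consider $(\R,<,f)$, where $f:[0,1]\to[2,3]$ is the Cantor function
shifted by $2$. The graph of $f$ is closed. The set $\Delta$ of values that $f$
takes on an interval is definable, and is dense and codense in $[2,3]$. Every
increasing homeomorphism of $[2,3]$ preserving $\Delta$ extends to an
automorphism. So does every increasing homeomorphism of an interval that lies in
a fibre of $f$ or outside $[0,1]\cup[2,3]$. Hence the stabiliser of a finite set
fixes only finitely many points, and no set has a definable order of
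type~$\omega$.
\end{example}

\section{Preliminaries}

\subsection{Pseudo-finite families}

Definable subsets and finite unions of pseudo-finite sets are pseudo-finite. So
is a bounded definable subset of $\K$ whose points are at mutual distance at
least some $s>0$. We need a notion of finiteness for families whose members may
have no canonical parameters in $\K$.

\begin{definition}
A definable family $(Y_i)_{i\in I}$ is \textbf{pseudo-finite} if there is a
definable total preorder $\preceq$ on $I$ such that every non-empty definable
subset of $I$ has a least and a greatest element, and $Y_i=Y_j$ whenever
$i\preceq j\preceq i$.
\end{definition}

Definable statements can be proved by induction on such an $I$: a least
counterexample $i$ is either least in $I$ or has a predecessor, that is, a
greatest $j\prec i$. Families indexed by pseudo-finite sets are pseudo-finite.
Preorders of this kind are closed under concatenation and lexicographic product.

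\begin{lemma}\label{lem:ind}
\leavevmode
\begin{enumerate}
\item The union of a pseudo-finite family of nowhere dense (resp.\ pseudo-finite)
sets is nowhere dense (resp.\ pseudo-finite). In particular, definable functions
$\K\to\K$ map pseudo-finite sets to pseudo-finite sets.
\item Every definable linear order on a non-empty pseudo-finite set has a least
and a greatest element.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), prove the assertion for $\bigcup_{j\preceq i}Y_j$ by induction on $i$.
For (2), use induction along the order of $\K$.
\end{proof}

\begin{lemma}\label{lem:power}
Let $(Y_i)_{i\in I}$ be a pseudo-finite family of subsets of $\K^n$. Let
$(W_a)_{a\in A}$ be a definable family in which each $W_a$ is the intersection of
some of the $Y_i$. Then $(W_a)_{a\in A}$ is pseudo-finite.
\end{lemma}
\begin{proof}
We may assume $I\neq\emptyset$. Put $S_a:=\{i\in I:W_a\subseteq Y_i\}$. This set
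determines $W_a$, and is a union of classes of the preorder on $I$. For $i\in I$,
let $a\preceq_i b$ mean that either $S_a$ and $S_b$ agree on $\{j:j\preceq i\}$,
or a least $j$ at which they differ lies in $S_b$. This is a total preorder on
$A$, definable uniformly in $i$.

Fix a non-empty definable $A'\subseteq A$. We show by induction on $i$ that $A'$
has a $\preceq_i$-least element. Let $A''$ be the set of $\preceq_j$-least
elements of $A'$, where $j$ is a predecessor of $i$; if $i$ is least, let
$A'':=A'$. Any $a\in A''$ with $i\notin S_a$ is $\preceq_i$-least in $A'$. If
there is no such $a$, then every element of $A''$ is. Greatest elements are found
in the same way. For $i$ greatest in $I$, the preorder $\preceq_i$ is as
required.
\end{proof}

\begin{definition}
A \textbf{null sequence} is a non-empty definable $D\subseteq\K_{>0}$ such that
$\inf D=0$ and $D\cap[s,+\infty)$ is pseudo-finite for every $s>0$. A
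\textbf{gap} of a closed set $Z\subseteq\K$ is an interval $(a,b)$ disjoint from
$Z$ with $a,b\in Z$.
\end{definition}

\begin{lemma}\label{lem:gaps}
Let $Z\subseteq\K$ be d-compact and nowhere dense. For every $s>0$, the endpoints
of the gaps of length at least $s$ form a pseudo-finite set. If $Z$ is not
pseudo-finite, the lengths of its gaps form a null sequence. Hence, if there is
no null sequence, every nowhere dense definable subset of $\K$ is closed and
discrete.
\end{lemma}
\begin{proof}
The left endpoints of these gaps are at mutual distance at least $s$, and so are
the right endpoints. By Lemma~\ref{lem:ind}, their lengths also form a
pseudo-finite set. There is a gap between any two points of $Z$, so $Z$ is
pseudo-finite if the lengths have a positive lower bound.
\end{proof}

\subsection{Pseudo-countable sets}

\begin{lemma}\label{lem:order}
Let $Q$ be pseudo-countable.
\begin{enumerate}
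\item $Q$ has a definable linear order $\prec$ such that each
$\{x:x\preceq q\}$ is pseudo-finite.
\item $Q=\pi S$ for some definable discrete $S\subseteq\K^2$. In particular, $Q$
is definable in $\Ko$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Q$ be the union of the chain $(F_t)$ of pseudo-finite sets, and put
$F(q):=\bigcap\{F_t:q\in F_t\}$. The $F(q)$ form a chain. Order $Q$ by inclusion
of the $F(q)$, breaking ties by $<$. Then $\{x:x\preceq q\}\subseteq F(q)$.

(2) Fix $c>0$, and let $\delta(q)>0$ be the minimum of $c$ and the distance from
$q$ to $\{x:x\prec q\}$. For $q\neq q'$ we have
$\abs{q-q'}\geq\min(\delta(q),\delta(q'))$. So the graph $S$ of $\delta$ is
discrete. Discrete sets are locally closed, so $S$ is definable in $\Ko$.
\end{proof}

By Lemma~\ref{lem:ind}(2), every non-empty definable subset of $Q$ has a
$\prec$-least element.

\begin{lemma}\label{lem:cantor}
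If a pseudo-countable set $Q$ is dense in $(a,b)$, then $(a,b)\setminus Q$
contains a non-empty nowhere dense definable set without isolated points. Hence
pseudo-countable sets have empty interior, and if one of them is somewhere dense,
then $\K$ defines a Cantor set.
\end{lemma}
\begin{proof}
We may assume $Q\subseteq(a,b)$. For an open interval $J\subseteq(a,b)$, let
$m(J)$ be the $\prec$-least point of $Q\cap J$. Call $J$ a \emph{node} if each of
its endpoints is $a$, $b$, or a point of $Q$ preceding $m(J)$. The point $m(J)$
splits a node $J$ into two nodes, its left child $J0$ and its right child $J1$.
We write $J01$ for $(J0)1$, and so on.

For $q\in Q$, the maximal intervals in $(a,b)\setminus\{x:x\prec q\}$ are nodes.
So every $q\in Q$ is $m(J)$ for some node $J$, and every point of
$(a,b)\setminus Q$ lies in arbitrarily short nodes. If two nodes $J,J'$ meet and
$m(J)\preceq m(J')$, then the endpoints of $J$ are outside $J'$, so
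$J'\subseteq J$. If moreover $J'\neq J$, then $m(J)\notin J'$, so $J'$ is
contained in a child of $J$. In particular, a node has at most one parent.

Call the nodes of the form $J0111$ or $J1000$ \emph{bad}. The set
\[
G(J):=J0111\cup\{m(J)\}\cup J1000
\]
is an open interval. Let $C:=(a,b)\setminus\bigcup_J G(J)$, where $J$ ranges over
all nodes. Then $C$ is definable, closed in $(a,b)$ and disjoint from $Q$, hence
nowhere dense.

Call a node \emph{good} if no bad node contains it; $(a,b)$ is good. A child of a
good node is good unless it is itself bad. A bad node, its parent and its
grandparent are all left children or all right children. Therefore, if $J$ is
good and is not a right child, then $J1$, $J10$, $J11$, $J100$ and $J110$ are
good. The case of a right child is symmetric. So every good node $J$ has a good
child, and contains two good nodes whose closures are disjoint and lie in $J$.

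Let $J$ be good with $\cl J\subseteq(a,b)$. We claim that $\cl J$ meets $C$. For
each $q\in Q$ there is a good $J'\subseteq J$ with $m(J')\succ q$. Otherwise, by
Lemma~\ref{lem:ind}(2), some good $J'\subseteq J$ would have $m(J')$ as late as
possible, although $J'$ has a good child. The point $m(J')$ lies in no bad node,
since such a node would contain $J'$. So the d-compact sets
\[
\cl J\setminus\bigcup\{G(H):H\text{ a node},\ m(H)\preceq q\}\qquad(q\in Q)
\]
are non-empty. They form a chain, and Lemma~\ref{lem:compact} proves the claim.

Thus every good node contains two points of $C$. In particular
$C\neq\emptyset$. Each point of $C$ lies in arbitrarily short nodes, all of them
good, so it is not isolated. Finally, $\cl C$ is a Cantor set.
\end{proof}

\subsection{Unions of nowhere dense sets}\label{sec:baire}

Let $(B_n)$ be the statement that the union of any chain of nowhere dense subsets
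of $\K^n$ is nowhere dense. Applied twice, it gives the same conclusion for
monotone families. It follows that every somewhere dense $\Ds$ subset of $\K^n$
has interior.

\begin{lemma}\label{lem:pigeon}
Let $Y\subseteq\K^n\times\K^m$ be definable, with bounded projection on $\K^m$
and with $\pi Y$ somewhere dense. For every $s>0$ there is an open cube
$J\subseteq\K^m$ of side $s$ such that $\pi(Y\cap(\K^n\times J))$ is somewhere
dense.
\end{lemma}
\begin{proof}
Let $c$ be the supremum of the $a$ such that $\pi\{(u,y)\in Y:y_1\geq a\}$ is
somewhere dense. The part of $Y$ where $y_1>c-s/2$ has somewhere dense
projection, and the part where $y_1\geq c+s/2$ does not. So the part where
$\abs{y_1-c}<s/2$ does. Repeat with the other coordinates.
\end{proof}

\begin{lemma}\label{lem:KU}
Assume $(B_n)$. If $C\subseteq\K^n\times\K$ is definable, closed and nowhere
dense, then $\{u:C_u\text{ has interior}\}$ is nowhere dense.
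\end{lemma}
\begin{proof}
Let $Y_{r,s}:=\{(u,y):\abs y\leq r,\ [y-s,y+s]\subseteq C_u\}$. Suppose that
$\pi Y_{r,s}$ is somewhere dense. Lemma~\ref{lem:pigeon} gives a box $V$ and an
interval $J$ such that $J\subseteq C_u$ for a dense set of $u\in V$. Then
$V\times J\subseteq C$, which is impossible. Now apply $(B_n)$ to the monotone
family $(\pi Y_{r,s})$.
\end{proof}

\begin{proposition}\label{prop:baire}
If every pseudo-countable set is nowhere dense, then $(B_n)$ holds for all $n$.
\end{proposition}
\begin{proof}
\emph{The case $n=1$.} Suppose that a chain $(X_t)$ of nowhere dense sets has
union dense in an interval $[a,b]$. We may assume that each $X_t$ is a closed
subset of $[a,b]$ containing $a$ and $b$. The $X_t$ cannot all be pseudo-finite,
so there is a null sequence $D$ by Lemma~\ref{lem:gaps}.

Let $g(t)>0$ be the supremum of the lengths of the gaps of $X_t$. If $g(t)>s>0$
for all $t$, the sets $\{y\in[a,b-s]:(y,y+s)\cap X_t=\emptyset\}$ have a common
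point by Lemma~\ref{lem:compact}, contradicting density. So $\inf_t g(t)=0$. For
$e\in D$ let
\[
Z_e:=\{a,b\}\cup\cl\bigcup\{X_t:g(t)\geq e\}.
\]
This set is contained in any $X_{t'}$ with $g(t')<e$, so it is nowhere dense.

Let $F_s$ consist of the endpoints of the gaps of length at least $s$ of the sets
$Z_e$ with $e\geq s$. By Lemmas~\ref{lem:ind} and~\ref{lem:gaps}, $(F_s)_{s>0}$
is a chain of pseudo-finite sets. The endpoints of the gaps of $Z_e$ are dense in
$Z_e$, and each $X_t$ lies in some $Z_e$. So $\bigcup_s F_s$ is dense in $[a,b]$,
a contradiction.

\emph{From $n$ to $n+1$.} Suppose that a chain $(X_t)$ of nowhere dense sets has
union $X$ dense in a box $U\times J\subseteq\K^n\times\K$. We may assume that the
$X_t$ are d-compact. By Lemma~\ref{lem:KU} and $(B_n)$, after shrinking $U$, no
$(X_t)_u$ with $u\in U$ has interior. By $(B_1)$, $X_u$ is nowhere dense for all
$u\in U$. So $U$ is the union of the chain $(\pi Y_s)_{s>0}$, where
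\[
Y_s:=\{(u,y)\in U\times J:(y-s,y+s)\subseteq J\setminus X_u\}.
\]
By $(B_n)$, some $\pi Y_s$ is somewhere dense. Lemma~\ref{lem:pigeon} gives a box
$V\times J'\subseteq U\times J$ such that $X_u\cap J'=\emptyset$ for a dense set
of $u\in V$.

Let $B\subseteq V\times J'$ be the closure of a box. The closed sets
$\pi(X_t\cap B)$ form a chain whose union is dense in $\pi B$. By $(B_n)$, one of
them has interior. This contradicts the choice of $V$ and $J'$.
\end{proof}

\subsection{Bad fibres}\label{sec:fibres}

In this subsection we assume $(B_n)$ for all $n$. A property of $u\in\K^d$ holds
\textbf{generically} if it holds outside a nowhere dense set.

\begin{lemma}\label{lem:fibre}
Let $X\subseteq\K^d\times\K^m$ be definable.
\begin{enumerate}
\item If $\dim X\leq d$, then $\dim X_u\leq0$ generically.
\item Assume that, for every box $B$, the set $\pi(X\cap B)$ has interior or is
nowhere dense. Then $(\cl X)_u=\cl(X_u)$ generically.
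\end{enumerate}
\end{lemma}
\begin{proof}
Both parts are trivial if $d=0$.

(1) For each of the last $m$ coordinates, apply Lemma~\ref{lem:KU} to the closure
of the corresponding projection of $X$ to $\K^d\times\K$.

(2) The exceptional set is the union of the monotone family $(\pi Y_{r,s})$,
where
\[
Y_{r,s}:=\{(u,y)\in\cl X:\abs y\leq r,\ \abs{y-z}\geq s\text{ for all }z\in X_u\}.
\]
Suppose that $\pi Y_{r,s}$ is somewhere dense. Take an open cube $J$ of side $s$
and a box $V$ in which $S:=\pi(Y_{r,s}\cap(\K^d\times J))$ is dense. Since
$Y_{r,s}\subseteq\cl X$, the set $\pi(X\cap(V\times J))$ is dense in $V$. Hence it
has interior, and meets $S$. But $X_u\cap J=\emptyset$ for $u\in S$. So every
$\pi Y_{r,s}$ is nowhere dense, and $(B_d)$ applies.
\end{proof}

\begin{proposition}\label{prop:noseq}
If there is no null sequence, then every $\Ds$ set, and every set definable in
$\Ko$, is constructible.
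\end{proposition}
\begin{proof}
By Lemma~\ref{lem:gaps}, a definable set of dimension $0$ lies in a product of
closed discrete sets, so it is closed. Let $X$ be $\Ds$ of dimension $d>0$; we use
induction on $d$. Consider any coordinate projection to $\K^d$. By
Lemma~\ref{lem:fibre}, generically $(\cl X)_u=\cl(X_u)=X_u$. So
$\dim\partial X<d$. Now
\[
X=(\cl X\setminus\cl\partial X)\cup(X\cap\cl\partial X),
\]
and the second set is $\Ds$ of dimension less than $d$. So $X$ is constructible.
It follows that the constructible sets are closed under projections, which gives
the last assertion.
\end{proof}

\section{Pseudo-constructible sets}\label{sec:pc}

\begin{proviso}
In this section there is a null sequence, and we fix one, $D$.
\end{proviso}

If $\K_{>0}$ contains a definable set that is unbounded, discrete and closed in
$\K$, let $E$ be such a set. Otherwise let $E:=\{+\infty\}$. Put
$\Lambda:=E\times D$, directed by
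\[
(r,s)\leq(r',s')\iff r\leq r'\text{ and }s\geq s'.
\]

\begin{definition}
A \textbf{system} on $\K^n$ is a definable family $(Y_i)_{i\in I}$ of closed
subsets of $\K^n$, together with a definable increasing family
$(I_t)_{t\in\Lambda}$ with union $I$, such that each $(Y_i)_{i\in I_t}$ is
pseudo-finite. We say that $Y_i$ has \textbf{level} $t$ if $i\in I_t$.

The \textbf{atom} $[p]$ of $p\in\K^n$ is the set of points that belong to exactly
the same $Y_i$ as $p$. A subset of $\K^n$, definable or not, is
\textbf{pseudo-constructible} if it is a union of atoms of some system.
\end{definition}

\begin{proposition}\label{prop:proj}
For every system $\mathcal Y$ on $\K^n\times\K^m$ there is a system $\mathcal Y'$
on $\K^n$ with the following property. For every $p\in\K^{n+m}$ there is a closed
definable set $W(p)$ such that
\[
p\in W(p)\subseteq[p]\qquad\text{and}\qquad[\pi p]'\subseteq\pi W(p),
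\]
where $[\,\cdot\,]$ and $[\,\cdot\,]'$ denote the atoms of $\mathcal Y$ and
$\mathcal Y'$.
\end{proposition}
\begin{proof}
Enlarge $\mathcal Y=(Y_i)_{i\in I}$ by the following closed sets:
\begin{itemize}
\item $Y_i^e:=\{p:\abs{p-q}\geq e\text{ for all }q\in Y_i\}$, for $i\in I$ and
$e\in D$; this has level $(r,s)$ when $i\in I_{(r,s)}$ and $e\geq s$;
\item the cubes $\{p:\abs p\leq e\}$, for $e\in E$; such a cube has level $(r,s)$
when $e\leq r$.
\end{itemize}
Using concatenation and lexicographic products, we see that the result is a
system $\mathcal Z$. Let $W_t(p)$ be the intersection of the members of
$\mathcal Z$ of level $t$ that contain $p$ (the whole space if there are none).
These sets are closed, uniformly definable, and decreasing in $t$. Put
$W(p):=\bigcap_tW_t(p)$.

Let $p'\in W(p)$. If $p\in Y_i$, then $p'\in Y_i$. If $p\notin Y_i$, then
$p\in Y_i^e$ for some $e\in D$, so $p'\in Y_i^e$ and $p'\notin Y_i$. Thus
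$W(p)\subseteq[p]$.

Let $\mathcal Y'$ consist of the sets
\[
\cl\pi W_{t'}(p)\qquad(t'\in\Lambda,\ p\in\K^{n+m}),
\]
such a set having level $t$ when $t'\leq t$. For $t'\leq t$, each $W_{t'}(p)$ is
an intersection of members of $\mathcal Z$ of level $t$. By
Lemma~\ref{lem:power} these sets form a pseudo-finite family, and hence so do the
closures of their projections. So $\mathcal Y'$ is a system.

Fix $p$ and $x'\in[\pi p]'$. Then $x'\in\cl\pi W_t(p)$ for every $t$. So, for
$t=(r,s)$,
\[
g(t):=\inf\{\abs y:(x,y)\in W_t(p)\text{ for some $x$ with }\abs{x-x'}\leq s\}
\]
is an element of $\K$, and $g$ is non-decreasing on $\Lambda$.

We claim that $g$ is bounded. Suppose first that $E\subseteq\K$, and choose
$e\in E$ with $\abs p\leq e$. For $r\geq e$ the set $W_{(r,s)}(p)$ lies in the
cube of radius $e$, so $g\leq e$. Suppose next that $E=\{+\infty\}$, and regard
$g$ as a function on $D$. If $g$ were unbounded, every bounded part of $g(D)$
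would lie in some $g(D\cap[s,+\infty))$, which is pseudo-finite. Then
$g(D)\setminus\{0\}$ would be closed, discrete and unbounded, contrary to the
choice of $E$. This proves the claim.

Take $R\in\K$ greater than all values of $g$. The d-compact sets
\[
\{(x,y)\in W_{(r,s)}(p):\abs{x-x'}\leq s,\ \abs y\leq R\}\qquad((r,s)\in\Lambda)
\]
are non-empty and downward directed. By Lemma~\ref{lem:compact} they have a
common point. It lies in $W(p)$, and it projects to $x'$ because $\inf D=0$.
\end{proof}

\begin{thm}\label{thm:pc}
Every set definable in $\Ko$, or in an expansion of $\Ko$ by pseudo-constructible
sets, is pseudo-constructible.
\end{thm}
\begin{proof}
A closed definable set is a union of atoms of the system with that single member.
This covers equality and parameters as well. The disjoint union of two systems on
$\K^n$ is a system, so the pseudo-constructible subsets of $\K^n$ form a Boolean
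algebra. The preimage of a system under a map
$x\mapsto(x_{\sigma(1)},\dots,x_{\sigma(k)})$ is a system, so we may add, permute
and identify variables. Finally, let $A$ be a union of atoms of $\mathcal Y$. For
$p\in A$, Proposition~\ref{prop:proj} gives
$[\pi p]'\subseteq\pi W(p)\subseteq\pi A$. So $\pi A$ is a union of atoms of
$\mathcal Y'$.
\end{proof}

So far we have made no tameness assumption. It enters only in the next lemma.

\begin{lemma}\label{lem:bd}
Assume $(B_n)$.
\begin{enumerate}
\item The boundary of a pseudo-constructible subset of $\K^n$ is contained in a
closed nowhere dense definable set.
\item If $A\subseteq\K^n\times\K^m$ is pseudo-constructible and $\pi A$ is
somewhere dense, then $A$ contains a d-compact set $C$ such that $\pi C$ has
interior.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(Y_i)$ be a system on $\K^n$. By Lemma~\ref{lem:ind}, each
$\bigcup_{i\in I_t}\bd Y_i$ is nowhere dense. Applying $(B_n)$ twice, we see that
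$Z:=\cl\bigcup_{i\in I}\bd Y_i$ is nowhere dense. A box disjoint from $Z$ is
definably connected, so it is contained in or disjoint from each $Y_i$. Hence it
lies in a single atom. This proves (1).

For (2), let $A$ be a union of atoms of $\mathcal Y$, and form $Z$ for the system
$\mathcal Y'$ of Proposition~\ref{prop:proj}. Choose $p\in A$ with
$\pi p\notin Z$. Then $W(p)\subseteq A$, and $\pi W(p)\supseteq[\pi p]'$ contains
a box. By $(B_n)$ we can take $C:=\{q\in W(p):\abs q\leq r\}$ for $r$ large
enough.
\end{proof}

\section{Proof of Thm.~\ref{thm:main}}\label{sec:proof}

$(1\Rightarrow2)$ is Lemma~\ref{lem:order}(2), and $(2\Rightarrow3)$ is
Proposition~\ref{prop:baire}.

$(3\Rightarrow1)$. Let $S_{r,s}$ be the set of $p\in S$ with $\abs p\leq r$ that
are at distance at least $s$ from the rest of $S$. An open square of side $s$
contains at most one point of $S_{r,s}$. Suppose that $\pi S_{r,s}$ is dense in
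an open interval $V$ of length at most $s$. Then Lemma~\ref{lem:pigeon}, applied
to $S_{r,s}\cap(V\times\K)$, gives a contradiction. So $\pi S$ is the union of a
monotone family of nowhere dense sets, and $(B_1)$ applies.

$(3\Rightarrow5)$. If there is a null sequence, use Theorem~\ref{thm:pc} and
Lemma~\ref{lem:bd}(1). Otherwise use Proposition~\ref{prop:noseq}, since
constructible sets have nowhere dense boundary.

$(5\Rightarrow4)$. A set with empty interior is contained in its boundary.

$(4\Rightarrow2)$. A pseudo-countable set is definable in $\Ko$ by
Lemma~\ref{lem:order}, and has empty interior by Lemma~\ref{lem:cantor}.

From now on assume (1)--(5). By (5), Lemma~\ref{lem:fibre}(2) applies to every
set definable in $\Ko$.

(I). There is a d-compact $C\subseteq A$ such that $\pi C$ contains a box $V$.
This follows from Lemma~\ref{lem:bd}(2) if there is a null sequence. Otherwise
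$A$ is $\Ds$ by Proposition~\ref{prop:noseq}, and it follows from $(B_n)$. For
$u\in V$, let $f(u)$ be the lexicographic minimum of $C_u$. The graph $\Gamma$ of
$f$ is definable in $\Ko$. By Lemma~\ref{lem:fibre}(2),
$(\cl\Gamma)_u=\{f(u)\}$ for all $u$ in a smaller box. Since $f$ is bounded,
Lemma~\ref{lem:compact} shows that it is continuous on that box.

(II). We may assume $A\neq\emptyset$. Let $P:=\pi A$ and $d:=\dim P$. Clearly
$d\leq\dim A\leq d+1$.

Let $e=1$, and choose a coordinate projection $\mu:\K^n\to\K^d$ with $\mu P$
somewhere dense. The fibres of $\cl(\mu\times\mathrm{id})(A)$ over $\mu P$ have
interior. By Lemma~\ref{lem:KU}, $(\mu\times\mathrm{id})(A)$ is somewhere dense,
so $\dim A=d+1$.

Let $e=0$, and suppose $\dim A=d+1$. A somewhere dense projection of $A$ to
$\K^{d+1}$ must involve the last coordinate $y$; say it is
$(x_1,\dots,x_d,y)$. By I, there are a box $V\times J\subseteq\K^d\times\K$ and a
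continuous definable $h:V\times J\to\K^{n-d}$ such that $(u,h(u,y),y)\in A$
throughout. By Lemma~\ref{lem:fibre}(1), there is $u\in V$ with $\dim P_u\leq0$.
Each coordinate of $y\mapsto h(u,y)$ is continuous with nowhere dense image, so
it is constant. Hence a fibre of $A$ contains $J$, contradicting $e=0$.
\hfill\qedsymbol

\subsection{Further results over the real field}

Hieronymi and Miller proved that, if an expansion of the real field does not
define $\Z$, then topological dimension, Assouad dimension and $\dim$ agree on
projections of closed definable sets \cite[Thm.~A]{HM20}. We extend this to the
whole open core, and even to its expansions in the style of \cite{FM01}.

\begin{thm}\label{thm:real}
Let $\Rs$ be an expansion of the real field that does not define $\Z$. Let
$\Rs^\sharp$ be the expansion of $\Rs^\circ$ by all subsets of $F^n$, for all $n$
and all nowhere dense $F\subseteq\R$ definable in $\Rs$. Then every non-empty set
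$A$ definable in $\Rs^\sharp$ has nowhere dense boundary, and its topological and
Assouad dimensions are both equal to $\dim A$.
\end{thm}
\begin{proof}
$\Rs$ is restrained by Corollary~\ref{cor:field}. Suppose first that there is no
null sequence. Then each $F$ is closed and discrete. It is also bounded, since
otherwise its reciprocals would yield a null sequence. So $F$ is finite,
$\Rs^\sharp=\Rs^\circ$, and $A$ is constructible by
Proposition~\ref{prop:noseq}.

Suppose next that there is a null sequence. We may take $F$ closed. Consider the
system consisting of $F$ and the half-lines $(-\infty,c]$, where $c$ is the
midpoint of a gap of $F$. Such a half-line has level $(r,s)$ when $\abs c\leq r$
and the gap has length at least $s$. Each point of $F$ is an atom. Pulling back
along the $n$ coordinates, we see that every subset of $F^n$ is
pseudo-constructible. By Theorem~\ref{thm:pc}, so is $A$.

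In both cases $\bd A$ is nowhere dense. Let $d:=\dim A$. By Lemma~\ref{lem:bd}(2),
or by constructibility, $A$ contains a compact set $C$ of dimension $d$ definable
in $\Rs$. By Lemma~\ref{lem:bd}(1), or by constructibility, each coordinate
projection of $A$ to $\R^{d+1}$ lies in a closed nowhere dense set definable in
$\Rs$. The intersection $C'$ of the preimages of these sets is closed, definable
in $\Rs$ and of dimension $d$, and $C\subseteq A\subseteq C'$. By
\cite[Thm.~A]{HM20}, both $C$ and $C'$ have topological and Assouad dimension
$d$. Both notions are monotone.
\end{proof}

In particular, these dimensions agree on all sets definable in the expansion of
the real field by the Cantor set of \cite{FKMS10}.

\section{D-minimal open core}\label{sec:dmin}

Let $X^{(k)}$ be the $k$-th Cantor--Bendixson derivative of $X$. Recall that $X$
is a union of $k$ discrete sets iff $X^{(k)}=\emptyset$. So, for fixed $k$, this
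is a first-order condition, and no Cantor set satisfies it.

\begin{proof}[Proof of Thm.~\ref{thm:closed}]
The ``only if'' directions hold because closed definable sets are definable in
$\Ko$; in (3), the bound $k$ comes from the compactness theorem. Each of the three
conditions on closed sets excludes Cantor sets. So for the converses $\K$ is
restrained by Lemma~\ref{lem:cantor}, and every $X\subseteq\K$ definable in $\Ko$
has closed nowhere dense boundary.

This gives (1) at once. For (2), if $X$ is non-empty and has empty interior, then
$\cl X=\bd X$ has an isolated point, which is an isolated point of $X$.

For (3), let $A\subseteq\K^m\times\K$ be definable in $\Ko$, and put
$B:=\{(u,y):y\in\bd(A_u)\}$. Let $P\subseteq\K^m$ be definable in $\Ko$. We show,
by induction on $\dim P$, that there is $k$ with $(B_u)^{(k)}=\emptyset$ for all
$u\in P$. We may assume $P\neq\emptyset$. Put
\[
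C:=\cl\bigl(B\cap(P\times\K)\bigr),\qquad
P':=\{u\in P:C_u\text{ has interior}\}.
\]
By Theorem~\ref{thm:main}(II), $\dim C\leq\dim P$, and therefore
$\dim P'<\dim P$. The hypothesis on $C$ gives a bound on $P\setminus P'$, and
induction gives one on $P'$. Take $P=\K^m$. The resulting bound is part of the
theory of $\Ko$, and $A_u\subseteq\inte(A_u)\cup B_u$. So $\Ko$ is d-minimal.

It remains to show that every $X\subseteq\K^n$ definable in $\Ko$ is
constructible. We use induction on $d:=\dim X$. For any set $Y$ put
$\rho Y:=Y\cap\cl\partial Y$. Then
$Y\setminus\rho Y=\cl Y\setminus\cl\partial Y$ is locally closed, and
$\rho Y\subseteq Y^{(1)}$. So it suffices to find $k$ with $\dim\rho^kX<d$.

Fix a coordinate projection to $\K^d$. If $Y\subseteq\K^n$ is definable in $\Ko$,
Lemma~\ref{lem:fibre}(2), applied to $Y$ and to $\partial Y$, shows that
$(\rho Y)_u=\rho(Y_u)$ generically. Hence, for each $k$, generically
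\[
(\rho^kX)_u=\rho^k(X_u)\subseteq(X_u)^{(k)}.
\]
By Lemma~\ref{lem:fibre}(1), $\dim X_u\leq0$ generically. For such $u$, each of
the $n-d$ unary projections of $X_u$ is a union of $l$ discrete sets, with $l$
independent of $u$. So $X_u$ is a union of $l^{n-d}$ discrete sets. For
$k\geq l^{n-d}$, the projection of $\rho^kX$ is therefore nowhere dense. There
are only finitely many coordinate projections, so $\dim\rho^kX<d$ for large $k$.
\end{proof}

\begin{corollary}
Assume that, in every elementary extension of $\K$, every closed nowhere dense
definable unary set is a finite union of discrete sets. Then $\K$ is restrained,
$\Ko$ is d-minimal, and every set definable in $\Ko$ is constructible.
\end{corollary}
\begin{proof}
By the compactness theorem, the condition in Theorem~\ref{thm:closed}(3) holds.
\end{proof}

When $\K$ expands a field, the $\mathcal F_\sigma$ sets of \cite{For10} are the
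projections of closed definable sets. The corollary shows that they are
constructible, and $(B_1)$ shows that $\K$ is definably Baire. This proves
\cite[Conj.~13.1]{For10}, with a hypothesis on closed sets only.

\end{document}
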